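\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\np}[1]{\langle #1\rangle}

\title{Abundance for hyperbolic foliations by curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study abundance for rank one foliations with hyperbolic leaves on projective
varieties of any dimension. Suppose that $\F$ has canonical singularities, that
$K_\F$ is nef of numerical dimension two, and that the geodesic flow along the
leaves is recurrent. We show that $K_\F$ is abundant unless the uniformising
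projective structures of the leaves vary holomorphically, as they do for Hilbert
modular foliations. This exception does not arise for smooth foliations all of
whose leaves are hyperbolic.

More generally, we define the variation of $\F$ and prove that
$\nu(K_\F)\ge 1+\Var\F$. For recurrent foliations of positive variation,
equality implies abundance.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The abundance conjecture predicts that the Kodaira dimension $\kappa$ of a
minimal model equals its numerical dimension $\nu$. For foliations this is false.
On surfaces, McQuillan and Brunella showed that the only exceptions are the
Hilbert modular foliations \cite{McQ08,Bru03}, and this theorem completed the
birational classification of foliated surfaces. Cascini, Mascharak and Spicer
\cite{CMS26} recently used the same exceptions to construct rank one foliations
on threefolds without flops and without canonical models.

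One would therefore like to know where else abundance can fail. In higher
dimension there are results in numerical dimension zero, see for example
\cite{LPT18,Dru21,CS21}. This paper concerns the range $2\le\nu<\dim X$, which
is empty for surfaces. There one has to produce an algebraic fibration from a
foliation whose leaves may be Zariski dense.

\medskip

We use three terms, made precise in \S\ref{s_poincare}. A rank one foliation is
\emph{hyperbolic} if almost every leaf is covered by the disc. It is then
\emph{Fuchsian} if the projective structures given by these coverings depend
holomorphically on the leaf. It is \emph{recurrent} if the geodesic flow along
the leaves satisfies Poincar\'e recurrence for the Lebesgue measure class. On a
projective manifold $X$, recurrence holds whenever $K_X-K_\F$ is
pseudo-effective (cf. Lemma \ref{l_recurrent}).

\begin{theorem}\label{t_two}
Let $X$ be a normal projective variety and let $\F$ be a rank one foliation on
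$X$ with canonical singularities, which is hyperbolic and recurrent. Suppose that
$K_\F$ is nef and $\nu(K_\F)=2$.

Then either $\kappa(K_\F)=2$ or $\F$ is Fuchsian.
\end{theorem}

In the smooth case the second possibility can be removed:

\begin{theorem}\label{t_smooth}
Let $X$ be a projective manifold and let $\F$ be a smooth rank one foliation on
$X$, all of whose leaves are hyperbolic. Suppose that $\F$ is recurrent, for
instance that $K_X-K_\F$ is pseudo-effective.

Then $K_\F$ is nef, and $\nu(K_\F)=2$ implies $\kappa(K_\F)=2$. In particular,
if $X$ is a threefold then abundance can fail only when $\nu(K_\F)=1$.
\end{theorem}

Both results follow from a statement in arbitrary numerical dimension. The
failure of $\F$ to be Fuchsian is measured by a Kodaira--Spencer map. It sends a
normal vector to a quadratic differential on the universal cover of the leaf, and
we denote its rank by $\Var\F$. Thus $\Var\F=0$ exactly when $\F$ is Fuchsian.
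For a family of curves, $\Var\F$ is Viehweg's variation \cite{Vie83}.

\begin{theorem}\label{t_main}
Let $X$ be a normal projective variety and let $\F$ be a hyperbolic rank one
foliation on $X$ with canonical singularities such that $K_\F$ is nef.

Then
\begin{enumerate}
\item $\nu(K_\F)\ge 1+\Var\F$; and
\item if $\F$ is recurrent and $\nu(K_\F)=1+\Var\F\ge2$, then
$\kappa(K_\F)=\nu(K_\F)$. Moreover, the nef reduction $X\dashrightarrow Z$ of
$K_\F$ has $\dim Z=\nu(K_\F)$ and maps $\F$ onto a rank one foliation on $Z$.
\end{enumerate}
\end{theorem}

These results are not a complete classification. We do not treat parabolic
foliations, we do not classify Fuchsian ones, and we do not know whether
recurrence can be dropped. An example in \S\ref{s_examples} suggests that it
cannot.

\medskip

As in Brunella's work, the starting point is the curvature $T$ of the leafwise
Poincar\'e metric, which is a positive current \cite{Bru03,Bru10}. The fibres of
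$X\dashrightarrow Z$ should be tangent to the kernel of $T$. However, this kernel
is only a measurable distribution, and a priori it has no leaves at all.

The proof has three steps. First, the Taylor coefficients of the Kodaira--Spencer
map give functions $F$ on the tangent bundle of the leaves, such that $F$ times a
top power of the curvature is a closed current. Secondly, a degenerating family
of Monge--Amp\`ere equations shows that every bounded Borel function of these
$F$ has the same property. This step is a general statement about positive
currents (cf. Proposition \ref{p_measurable}). Thirdly, recurrence implies that
these functions have maximal rank. Their level sets are then so small that the
closed positive currents which they carry are algebraic cycles.

For smooth families of compact curves, the equation \eqref{e_elliptic} below is
due to Wolpert \cite{Wol86} and, in the form used here, to Schumacher
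\cite{Sch12}. The link between the Kodaira--Spencer class and the uniformising
projective structure goes back to Zograf and Takhtajan \cite{ZT87}. Our use of
recurrence is in the spirit of Sullivan's rigidity theorem \cite{Sul81}.

\section{Preliminaries}

All varieties are defined over $\mathbb C$.

\subsection{Notations}\label{s_notation}

We follow \cite{CMS26} for foliations and their singularities. Let $X$ be a
normal projective variety of dimension $n$ and let $\F$ be a rank one foliation
on $X$ with canonical singularities. We fix a resolution $\pi\colon Y\to X$, with
$Y=X$ if $X$ is smooth, and we denote by $\G$ the induced foliation. Then
\[
K_\G=L+E,\qquad L\coloneqq\pi^*K_\F,
\]
where $E\ge0$ is $\pi$-exceptional. By a {\bf leaf} we mean a leaf of $\G$ in
$Y\setminus\operatorname{Sing}\G$. A {\bf flow box} is a chart $D\times B$, with
coordinates $(z,t)$, in which $\G$ is generated by $\partial_z$. Subscripts $z$
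and $\bar z$ denote Lie derivatives, while $\partial$ and $\db$ act in all the
variables. Holonomy defines a flat connection on the normal bundle of each leaf.

Unless another measure is named, ``almost every'' refers to Lebesgue measure. The
absolutely continuous part of a current $R$ of order zero is denoted by $R_\ac$.

\subsection{The Poincar\'e metric}\label{s_poincare}

We say that $\F$ is {\bf hyperbolic} if almost every leaf is a hyperbolic Riemann
surface.

\begin{theorem}[Brunella \cite{Bru10}]
If $\F$ is hyperbolic, then $K_\G$ has a singular Hermitian metric with
plurisubharmonic local weights $\varphi$ such that, in each flow box,
$2e^\varphi|dz|^2$ is the complete metric of curvature $-1$ of almost every leaf.
\end{theorem}

Brunella completes certain leaves by adding their vanishing ends. These lie in
the indeterminacy loci of his covering tubes, which have codimension at least
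two, so almost every leaf is unaffected.

We set $T\coloneqq\ddb\varphi$. In a flow box we have
\begin{equation}\label{e_liouville}
\varphi_{z\bar z}=e^\varphi .
\end{equation}
Averaging over small balls in $t$ shows that \eqref{e_liouville} holds for every
$t$ with $\varphi(\cdot,t)\not\equiv-\infty$. The uniformising projective
structure is given by the Schwarzian
\[
S\coloneqq\varphi_{zz}-\tfrac12\varphi_z^2,
\]
which satisfies $S_{\bar z}=0$. We say that $\F$ is {\bf Fuchsian} if, in every
flow box, $S$ agrees almost everywhere with a holomorphic function of $(z,t)$.

The time-one map of the geodesic flow along the leaves is defined almost
everywhere on the circle bundle of $T_\G$. We say that $\F$ is {\bf recurrent}
if, for every Borel set $U$, almost every point of $U$ returns to $U$ infinitely
often under this map.

\begin{lemma}\label{l_recurrent}
If $\F$ is hyperbolic and $K_Y-K_\G$ is pseudo-effective, then $\F$ is recurrent.
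\end{lemma}

\begin{proof}
Let $\psi$ be a plurisubharmonic weight on the conormal determinant $K_Y-K_\G$.
By \cite{Dem02}, the twisted $(n-1)$-form defining $\G$ is closed for the
associated connection. In a flow box this says that $\psi$ does not depend on
$z$. Thus $e^\psi$ defines a holonomy invariant transverse measure. Its product
with the area along the leaves has density a multiple of $e^{\varphi+\psi}$,
which is locally bounded on $Y$ and positive almost everywhere. Hence the
geodesic flow preserves a finite measure in the Lebesgue class, and Poincar\'e's
recurrence theorem applies.
\end{proof}

\subsection{Bedford--Taylor forms}

Since $\varphi$ is not smooth in $t$, we need a calculus in which to
differentiate it. Let $\mathcal D$ be the algebra of functions which are locally
complex linear combinations of bounded plurisubharmonic functions. A {\bf
Bedford--Taylor form} is a finite sum of expressions
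\[
u_0\,D_1u_1\wedge\dots\wedge D_ku_k,\qquad u_i\in\mathcal D,\quad
D_i\in\{\partial,\db,\partial\db\}.
\]

\begin{lemma}\label{l_BT}
Each such expression defines a current of order zero, namely the weak limit
obtained by smoothing the $u_i$ by convolution. The limits in the different $u_i$
may be taken in any order. The restriction of this current to a plurifine open
set depends only on the restrictions of the $u_i$. Moreover:
\begin{enumerate}
\item these currents form a differential algebra;
\item a positive Bedford--Taylor form stays positive when multiplied by $\ddb u$,
with $u$ bounded and plurisubharmonic, or by $i\zeta\wedge\bar\zeta$, with
$\zeta$ a Bedford--Taylor $(1,0)$-form, and the usual Cauchy--Schwarz
inequalities hold;
\item if no $D_i$ equals $\partial\db$, then the current is given by the
pointwise product, which is locally integrable;
\item if the $u_i$ are plurisubharmonic, then
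$(\bigwedge_i\ddb u_i)_\ac=\bigwedge_i(\ddb u_i)_\ac$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the $u_i$ are non-negative and plurisubharmonic, so that
$2i\partial u_i\wedge\db u_i\le\ddb u_i^2$. Let $w$ be the difference of two
smoothings of a function which occurs in a first order factor. By
Cauchy--Schwarz, the resulting change has mass at most
$C(\int\chi\, i\partial w\wedge\db w\wedge R)^{1/2}$. Here $\chi$ is a cut-off
function and $R$ is a product of Hessians of uniformly bounded plurisubharmonic
functions. This tends to zero, by integration by parts and convergence in
capacity \cite{BT82}. So, up to an error which is uniformly small in mass, the
first order factors may be taken to be smooth. The convergence theorem of
\cite{BT82} then gives the existence of the limit, and (3) follows as well.
Plurifine locality follows from \cite{BT87} and the same inequality.

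To multiply a form by another one, we may smooth only the second. Hence the
product depends only on the underlying currents, and (1) and (2) follow.

By \cite{GLZ19}, a bounded plurisubharmonic function $u$ on an open set of
$\mathbb C^d$ has Monge--Amp\`ere measure at least $g\in L^1$ if and only if
$\frac1d\sum h^{a\bar b}u_{a\bar b}\ge g^{1/d}$ for every constant positive
matrix $h$ of determinant one. Thus the absolutely continuous part of this
measure is $\det(u_{a\bar b})_\ac$, and (4) follows by polarisation.
\end{proof}

\subsection{Non-pluripolar products}\label{s_np}

Let $(M,\omega)$ be a compact K\"ahler manifold. For a closed positive
$(1,1)$-current $T$ on $M$, let $\mathcal P(T)$ be the set of bounded functions
$u$ with $T+\ddb u\ge0$. Each such $u$ is a difference of two
quasi-plurisubharmonic functions, and is defined outside a pluripolar set.

We write $\np{\,\cdot\,}$ for the non-pluripolar product \cite{BEGZ10}. We also
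allow one factor to be a closed positive current of any bidegree, as in
\cite{Vu21}. We use two facts.
\begin{itemize}
\item[(a)] The mass of $\np{T_1\wedge\dots\wedge T_k\wedge R}$ against a product
of K\"ahler forms does not decrease when the $T_i$ are replaced by less singular
currents in the same classes \cite{Vu21}. In particular, it is unchanged if $T_i$
is replaced by $T_i+\ddb u$ with $u\in\mathcal P(T_i)$.
\item[(b)] If $u,w$ are bounded differences of quasi-plurisubharmonic functions
and $R$ is a non-pluripolar product of $\dim M-1$ closed positive
$(1,1)$-currents, then
$\int w\,\ddb u\wedge R=-\operatorname{Re}\int i\partial w\wedge\db u\wedge R$
\cite{Lu21}.
\end{itemize}

\begin{lemma}\label{l_cutoff}
Let $\psi\le0$ be quasi-plurisubharmonic on $M$, let $R$ be a closed positive
current with no mass on pluripolar sets and let $h$ be a bounded Borel function.
Suppose that, on each set $\{\psi>-j\}$, the currents $R$ and $hR$ are locally
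given by Bedford--Taylor forms, and that the differential of the second form
vanishes there.

Then $hR$ is closed.
\end{lemma}

\begin{proof}
We may assume $0\le h\le1$. Let $\chi_j\coloneqq\max(1+\psi/j,0)$, so that
$\chi_jhR\to hR$ and $d(\chi_jhR)=d\chi_j\wedge hR$. Let $(e,e)$ be the
bidimension of $R$. Since $\ddb\chi_j\ge-C\omega/j$, we have
\[
\int i\partial\chi_j\wedge\db\chi_j\wedge R\wedge\omega^{e-1}
=-\int\chi_j\,\ddb\chi_j\wedge R\wedge\omega^{e-1}=O(1/j).
\]
By Cauchy--Schwarz, $d\chi_j\wedge hR\to0$.
\end{proof}

We return to the curvature $T$ of the Poincar\'e metric. Since $E$ is effective
and exceptional, $T-2\pi[E]$ is a positive current in the class $2\pi L$, with
the same non-pluripolar powers as $T$. Suppose that $L$ is nef. Adding a small
K\"ahler form and applying (a), we obtain
\begin{equation}\label{e_nef}
\{\np{T^k}\}\cdot\alpha_1\cdots\alpha_{n-k}\le(2\pi L)^k\cdot
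\alpha_1\cdots\alpha_{n-k}
\end{equation}
for all nef classes $\alpha_i$. In particular, $\np{T^k}=0$ for $k>\nu(L)$.

\section{The Kodaira--Spencer form}

In this section $\F$ is hyperbolic. We define its variation and use it to
construct closed currents.

\subsection{Structure equations}

In a flow box, consider the plurifine open sets
$B_j\coloneqq\{t\mid\varphi(0,t)>-j\}$.

\begin{lemma}\label{l_regular}
After shrinking $D$, for every $j$ the function $\varphi$ agrees on $D\times B_j$
with a function all of whose derivatives in $z,\bar z$ lie in $\mathcal D$.
Moreover, each set $\{\varphi>-j\}$ is contained in some $D\times B_{j'}$.
\end{lemma}

\begin{proof}
The functions $\varphi$ and $\varphi_{z\bar z}\ge0$ are bounded above. By
Harnack's inequality, $C-\varphi(z,t)$ is comparable to $C-\varphi(0,t)$ on a
smaller disc. This gives the last assertion.

Choose $\chi(t)\in\mathcal D$ equal to $1$ on $B_j$ and to $0$ outside $B_{j+1}$,
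and let $f\coloneqq\chi\varphi$. Then $f$ and $f_{z\bar z}=\chi e^\varphi$ lie in
$\mathcal D$. Cutting off the fundamental solution gives
$f=k_0*f+k_1*f_{z\bar z}$, with convolution in $z$, where $k_0$ is smooth and
$\nabla k_1$ is integrable. Convolution with a compactly supported integrable
kernel preserves $\mathcal D$. We conclude by induction on the order of the
derivative, for all $j$ at once.
\end{proof}

The following computations take place among Bedford--Taylor forms on
$D\times B_j$. Lie derivatives and contractions along $\partial_z$ and
$\partial_{\bar z}$ obey the usual rules, as one sees by smoothing. They preserve
identities on $D\times B_j$, since they commute with multiplication by functions
of $t$. Define
\[
\theta\coloneqq e^{-\varphi}\partial\varphi_{\bar z},\qquad
\sigma\coloneqq e^\varphi\theta\wedge\bar\theta,\qquad
\gamma\coloneqq\partial\db\varphi-\sigma,
\]
\[
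q_0\coloneqq\db S,\qquad q_{j+1}\coloneqq(q_j)_z-(j+2)\varphi_zq_j .
\]
Then $\theta(\partial_z)=1$, while $\gamma$ and the $q_j$ involve neither $dz$
nor $d\bar z$. The coefficients of $T$ which involve $dz$ or $d\bar z$ are
integrable, and $i\gamma$ is the corresponding Schur complement. Thus
$i\gamma\ge0$.

The forms $\sigma$ and $\gamma$ do not depend on the flow box. A change of flow
box adds a holomorphic term to $S\,dz^2$, so $q_0\,dz^2$ is also intrinsic. The
tensors $q_j\,dz^{j+2}$ are its covariant derivatives along the leaves.

\begin{lemma}\label{l_structure}
Let $\mathcal J$ be the module spanned by the forms $\bar\theta\wedge q_a$,
$q_a\wedge q_b$ and $\partial_z^a\gamma$, over the ring generated by
$e^{\pm\varphi}$ and the derivatives of $\varphi$ in $z,\bar z$.

Then
\begin{gather}
\theta_z=\partial\varphi-\varphi_z\theta,\qquad
\theta_{\bar z}=e^{-\varphi}\bar q_0,\label{e_theta}\\
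\gamma_{z\bar z}=e^\varphi\gamma-e^{-\varphi}\bar q_0\wedge q_0,
\label{e_elliptic}\\
dq_j\equiv(j+2)\,\partial\varphi\wedge q_j+\theta\wedge q_{j+1}
\pmod{\mathcal J}.\label{e_bianchi}
\end{gather}
\end{lemma}

\begin{proof}
The equations \eqref{e_theta} follow from \eqref{e_liouville} and the
definitions. They give
\[
\sigma_z=\partial\varphi\wedge\db\varphi_z+\theta\wedge q_0 .
\]
Differentiating again, and using $(q_0)_{\bar z}=0$, we find
\begin{align*}
\sigma_{z\bar z}&=e^\varphi(\sigma+\partial\varphi\wedge\db\varphi)
+e^{-\varphi}\bar q_0\wedge q_0,\\
\sigma_{zz}-\varphi_z\sigma_z&=\partial\varphi_z\wedge\db\varphi_z
+2\partial\varphi\wedge q_0+\theta\wedge q_1 .
\end{align*}
Since $(\sigma+\gamma)_{z\bar z}=\partial\db e^\varphi$, the first line gives
\eqref{e_elliptic}. Since
\[
dq_0=\partial\db S=(\sigma+\gamma)_{zz}-\varphi_z(\sigma+\gamma)_z
-\partial\varphi_z\wedge\db\varphi_z,
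\]
the second line gives \eqref{e_bianchi} for $j=0$.

By \eqref{e_theta}, $\mathcal J$ is stable under $\partial_z$. Assume
\eqref{e_bianchi} for $j$ and set $w\coloneqq j+2$. Then
\[
(dq_j)_z\equiv w\,\partial\varphi_z\wedge q_j
+(w+1)\,\partial\varphi\wedge q_{j+1}+\theta\wedge q_{j+2}+w\varphi_z\,dq_j .
\]
We have $dq_{j+1}=(dq_j)_z-w\,d\varphi_z\wedge q_j-w\varphi_z\,dq_j$ and
$d\varphi_z=\partial\varphi_z+e^\varphi\bar\theta$. Thus \eqref{e_bianchi} holds
for $j+1$.
\end{proof}

\subsection{Variation}

On the universal cover of almost every leaf, each real flat normal vector field
$v$ defines a holomorphic quadratic differential $q_v\coloneqq q_0(v)\,dz^2$. Let
$\mathcal Q$ be the complex vector space formed by the $q_v$, and let
$\mathcal K\coloneqq\{v\mid q_v=0\}$. The {\bf variation} $\Var\F$ is the
essential supremum of $\dim\mathcal Q$. At each point of the leaf, the forms
$q_j$ span a space of dimension $\dim\mathcal Q$, whose annihilator is
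$\mathcal K$.

Note that $\Var\F=0$ if and only if $\F$ is Fuchsian. Indeed, $\varphi$ is
locally in $W^{1,a}$ for $a<2$ and in $L^b$ for $b<\infty$. The convolution
formula in Lemma \ref{l_regular} then shows that $S\in W^{1,1}_{\rm loc}$.

Let $c\coloneqq(i\gamma)_\ac$. We regard it as a semi-positive Hermitian form on
the normal bundle, and write $c(v)$ for the squared length of $v$.

\begin{lemma}\label{l_estimate}
Along almost every leaf, $c$ is smooth and:
\begin{enumerate}
\item $i\bar q_j\wedge q_j\le C_je^{(j+2)\varphi}c$, where $C_j$ depends only on
$j$;
\item if $v$ is flat, then the mean of $c(v)$ on the circle of centre $x$ and
radius $s$ in the universal cover is at most $c(v)(x)\cosh s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Disintegrate the coefficients of $\gamma$ over $B_j$. The conditional measures
satisfy the elliptic equation \eqref{e_elliptic} on the discs $D\times\{t\}$, so
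they are smooth. Hence $c$ is the part of $i\gamma$ which lies over the
absolutely continuous part of the measure on $B_j$. It is smooth and satisfies
\eqref{e_elliptic} along almost every leaf. In terms of the hyperbolic Laplacian,
\[
(2-\Delta)\,c(v)=2e^{-2\varphi}|q_0(v)|^2 .
\]
As $c(v)\ge0$, Green's formula on the unit ball around $x$ bounds the $L^2$ norm
of $q_v$ on a smaller ball by a constant times $c(v)(x)^{1/2}$. The Cauchy
estimates give (1). For (2), we have $\Delta c(v)\le2c(v)$, and $\cosh s$ is the
radial solution of $\Delta f=2f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}(1)]
Let $r\coloneqq\Var\F$. By Lemma \ref{l_estimate}(1), the form $T_\ac=i\sigma+c$
has rank at least $r+1$ on a set of positive measure. Thus $\np{T^{r+1}}\neq0$ by
Lemma \ref{l_BT}(4), and we conclude by \eqref{e_nef}.
\end{proof}

We will also need one pointwise derivative of $q_0$ in the transverse directions.

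\begin{lemma}\label{l_diff}
The maps $t\mapsto\varphi(\cdot,t)$ and $t\mapsto q_0(\cdot,t)$, with values in
$C^\infty(D)$, are approximately differentiable at almost every $t$. Along almost
every leaf, \eqref{e_theta} and \eqref{e_bianchi} hold pointwise for the
approximate derivatives, with $i\gamma$ replaced by $c$.
\end{lemma}

\begin{proof}
Suppose that $f$ is bounded and that its Laplacian is a measure. By
\cite{Haj96,ABC14}, $\nabla f$ is almost everywhere differentiable in the $L^1$
sense, and locally
\[
|\nabla f(t)-\nabla f(t')|\le|t-t'|\,(I(t)+I(t')),
\]
where the weak $L^1$ norm of $I$ is controlled by $\sup|f|$ and the mass of the
Laplacian.

Multiply the functions of Lemma \ref{l_regular} representing $\varphi$ and $S$ by
a cut-off in $z$, and expand in Fourier series in $z$. The coefficients $f_l(t)$
and the masses of their Laplacians decrease rapidly in $l$. By Borel--Cantelli,
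so do $\nabla f_l(t)$ and $I_l(t)$, uniformly outside a set of arbitrarily small
measure. We may therefore differentiate term by term, which proves the first
assertion.

Blowing up at a point of $L^1$ differentiability shows that the pointwise
differential of $q_0$ is $(dq_0)_\ac$ almost everywhere. So \eqref{e_theta}, and
\eqref{e_bianchi} for $j=0$, hold pointwise almost everywhere. All terms are
smooth along almost every leaf, and the induction in Lemma \ref{l_structure}
applies unchanged.
\end{proof}

\subsection{Closed currents on the tangent bundle}\label{s_frames}

From now on we assume that
\begin{equation}\label{e_assume}
r\coloneqq\Var\F\ge1\qquad\text{and}\qquad\np{T^{r+2}}=0 .
\end{equation}
Let $A_0\subset Y$ be the union of the leaves with $\dim\mathcal Q=r$. Since $c$
has rank at most $r$, Lemma \ref{l_estimate}(1) gives
\begin{equation}\label{e_kernel}
\ker c=\mathcal K\quad\text{along almost every leaf in }A_0 .
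\end{equation}

Let $p\colon\widehat Y\to Y$ be the $\mathbb P^1$-bundle which compactifies the
total space of $T_\G$. Write a tangent vector as $\xi\partial_z$ and set
\[
\varrho\coloneqq|\xi|^2e^\varphi,\qquad\vartheta\coloneqq\partial\log\varrho,
\qquad\widehat T\coloneqq p^*T+\ddb\log(1+\varrho).
\]
Near infinity we use the potential $\log(|\xi|^{-2}+e^\varphi)$ for the last
term. Then $\widehat T$ is a closed positive current on $\widehat Y$, and outside
a pluripolar set
\begin{equation}\label{e_That}
\widehat T=\frac{1+2\varrho}{1+\varrho}\,T
+\frac{\varrho}{(1+\varrho)^2}\,i\vartheta\wedge\bar\vartheta .
\end{equation}
Thus $\np{\widehat T^{r+3}}=0$.

The forms $Q_j\coloneqq\xi^{j+2}q_j$ do not depend on the flow box. For
$J=(j_1,\dots,j_r)$, let $Q_J\coloneqq Q_{j_1}\wedge\dots\wedge Q_{j_r}$, and
define $q_J$ similarly. Let $J_0\coloneqq(0,\dots,r-1)$. Then $q_{J_0}$ is a
Wronskian, so it has isolated zeros on almost every leaf in $A_0$. Hence the set
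$A\coloneqq\{Q_{J_0}\neq0\}$ equals $p^{-1}(A_0)$ up to a null set. We remove
from $A$ a null set which carries the singular part of $\np{\widehat T^{r+2}}$.
On $A$ we may write $Q_J=g_JQ_{J_0}$, and we define
\[
\Phi\coloneqq(\varrho,(g_J)_J)\colon A\to\mathbb R^{\mathbb N}.
\]

\begin{proposition}\label{p_closed}
Let $\beta=\sum a_JQ_J$ be a finite sum with constant coefficients and let
$\chi\ge0$ be smooth with compact support in $(0,\infty)$.

Then
\[
\Xi\coloneqq\chi(\varrho)\,i^{r^2}\bar\beta\wedge\beta\wedge\widehat T^2
\]
defines a closed, absolutely continuous current on $\widehat Y$. We have
$\Xi=F\np{\widehat T^{r+2}}$, where $F$ is bounded, $F=0$ outside $A$, and
\[
F=\chi(\varrho)\Bigl|\sum a_Jg_J\Bigr|^2F_0\quad\text{on }A
\]
for a function $F_0>0$ which depends on neither $\beta$ nor $\chi$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{e_kill}
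\bar q_J\wedge\partial_z^a\gamma=0\qquad\text{for all }J\text{ and }a\ge0 .
\end{equation}
We have $i\sigma\le T$ and, locally, $i\bar q_j\wedge q_j\le CT$. Replacing one
factor at a time, Lemma \ref{l_BT}(2) gives
\[
0\le i^{r^2}\bar q_J\wedge q_J\wedge i\sigma\wedge T\le CT^{r+2}=0
\]
on $D\times B_j$. Thus $\bar q_J\wedge q_J\wedge\sigma\wedge\gamma=0$.
Contracting with $\partial_z$ and $\partial_{\bar z}$ gives
$\bar q_J\wedge q_J\wedge\gamma=0$. As $i\gamma\ge0$, Cauchy--Schwarz yields
$\bar q_J\wedge\gamma=0$. The module spanned by the $\bar q_J$ is stable under
$\partial_z$, so \eqref{e_kill} follows by induction on $a$.

By \eqref{e_That} and \eqref{e_kill}, the form $\bar\beta\wedge\widehat T^2$ is a
multiple of
\[
\bar\beta\wedge\theta\wedge\bar\theta\wedge\vartheta\wedge\bar\vartheta .
\]
Hence $\Xi$ is absolutely continuous, by Lemma \ref{l_BT}(3). Almost everywhere
on $A$, the form $\widehat T_\ac$ has rank $r+2$, and its kernel is the common
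kernel of $\theta$, $\vartheta$ and the $q_j$. This gives the formula for $F$.
Lemma \ref{l_estimate}(1) says that
$i\bar Q_j\wedge Q_j\le C_j\varrho^{j+2}\widehat T_\ac$, so $F$ is bounded.

By \eqref{e_bianchi}, each term of $d\beta$ contains one of the following: a
factor $\vartheta$, $\theta$ or $\bar\theta$; a product of $r+1$ of the $q_j$,
which is zero; or a factor $\partial_z^a\gamma$. Therefore
$d\beta\wedge\bar\beta\wedge\widehat T^2=0$, and the same holds for the conjugate
form. Moreover, $d\varrho=\varrho(\vartheta+\bar\vartheta)$. Thus $d\Xi=0$ as a
Bedford--Taylor form.

We conclude by Lemma \ref{l_cutoff}. For $\psi$ we take the sum of a potential of
$p^*T$ and a quasi-plurisubharmonic function with poles along
$p^{-1}(\operatorname{Sing}\G)$ and along the sections $\xi=0,\infty$.
\end{proof}

\section{Closed subcurrents}

If $R$ and $FR$ are closed currents and $F$ is only measurable, it is not clear
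that $F^2R$ is closed. The goal of this section is to prove such a chain rule for
top powers of positive $(1,1)$-currents. No foliation is involved, and
$(M,\omega)$ is a compact K\"ahler manifold of dimension $d$.

\begin{lemma}\label{l_MA}
Let $T$ be a closed $(1,1)$-current on $M$ which dominates a K\"ahler form, and
let $f$ be a Borel function with $\frac12\le f\le\frac32$.

Then there exists $u\in\mathcal P(T)$ such that $|u|\le1$ and
\[
\np{(T+\ddb u)^d}=e^uf\np{T^d}.
\]
\end{lemma}

\begin{proof}
Write $T=\eta+\ddb\phi$ with $\eta$ smooth, and set
$\operatorname{MA}(\psi)\coloneqq\np{(\eta+\ddb\psi)^d}$. Let $\mathcal E$ be the
class of $\eta$-plurisubharmonic functions of full mass relative to the model
potential $P_\eta[\phi]$. We use the following results from \cite{DDL21,DDL23}.
The class $\mathcal E$ contains $\phi$. For every non-zero finite non-pluripolar
measure $\mu$, the equation $\operatorname{MA}(\psi)=e^\psi\mu$ has a solution in
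$\mathcal E$. The comparison and domination principles hold in $\mathcal E$. They
imply that $\psi\le\psi'$ whenever $\operatorname{MA}(\psi)\ge e^\psi\mu$ and
$\operatorname{MA}(\psi')\le e^{\psi'}\mu$, even if $\mu$ is only
$\sigma$-finite.

Let $\mu_j\coloneqq e^{-\max(\phi,-j)}f\operatorname{MA}(\phi)$, and let $\psi_j$
be the corresponding solution. The $\mu_j$ increase to
$\mu\coloneqq e^{-\phi}f\operatorname{MA}(\phi)$. By comparison, the $\psi_j$
decrease and $\psi_j\ge\phi-1$. So their limit $\psi$ lies in $\mathcal E$. On
each plurifine open set $\{\phi>-j_0\}$ the $\psi_j$ are uniformly bounded, and
hence $\operatorname{MA}(\psi)=e^\psi\mu$ by \cite{BT87}. A last comparison gives
$\psi\le\phi+1$, and we take $u\coloneqq\psi-\phi$.
\end{proof}

\begin{proposition}\label{p_measurable}
Let $T$ be a closed positive $(1,1)$-current on $M$ and let $1\le k<d$ be such
that $\np{T^k}\ne0$ and $\np{T^{k+1}}=0$. Let
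$m\coloneqq\np{T^k}\wedge\omega^{d-k}$ and let $\Sigma$ be the $\sigma$-algebra
generated by $\mathcal P(T)$ and the $m$-null sets.

Then:
\begin{enumerate}
\item if $h$ is bounded and $\Sigma$-measurable, then $h\np{T^k}$ is closed;
\item if $F\ge0$ is bounded and $F\np{T^k}$ is closed and absolutely continuous,
then $F$ is $\Sigma$-measurable.
\end{enumerate}
\end{proposition}

\begin{proof}
All products in this proof are non-pluripolar, and we omit the brackets.

(1) Let $u\in\mathcal P(T)$ with $u\le0$. Then $e^u\in\mathcal P(T)$ as well. By
\S\ref{s_np}(a), the positive currents $(T+\ddb u)\wedge T^k$ and
$(T+\ddb e^u)\wedge T^k$ have the same mass as $T^{k+1}$, so they vanish. Hence
$i\partial u\wedge\db u\wedge T^k=0$ and, by Cauchy--Schwarz, $du\wedge T^k=0$.
Lemma \ref{l_cutoff} now proves (1) when $h$ is a polynomial in elements of
$\mathcal P(T)$. The monotone class theorem gives the general case.

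\medskip

(2) Let $G\coloneqq F-\mathbb E[F\mid\Sigma]$, the conditional expectation being
taken for $m$. Suppose that $G\neq0$. Then $\int FG\,dm=\int G^2dm>0$. So for
small $s>0$ the function $f\coloneqq1+sG$ satisfies $\frac12\le f\le\frac32$ and
\begin{equation}\label{e_f}
\int F\log f\,dm>0,\qquad\int u(1-f)\,dm=0\quad\text{for all }u\in\mathcal P(T).
\end{equation}
Let $T_\epsilon\coloneqq T+\epsilon\omega$. By Lemma \ref{l_MA}, there are
positive currents $T'_\epsilon=T_\epsilon+\ddb u_\epsilon$ with
\[
|u_\epsilon|\le1,\qquad(T'_\epsilon)^d=e^{u_\epsilon}f\,T_\epsilon^d .
\]
Note that $T_\epsilon^d=\binom dk\epsilon^{d-k}(m+O(\epsilon))$ in total
variation.

\medskip

\emph{Step 1: the $u_\epsilon$ tend to zero.} Along a sequence $\epsilon\to0$,
the $u_\epsilon$ converge in $L^1(M)$ to some $u\in\mathcal P(T)$, and converge
weakly in $L^2(m)$. The weak limit is also $u$. Indeed, suitable convex
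combinations of the tails converge to it $m$-almost everywhere. By Hartogs'
lemma, their upper limit equals $u$ outside a pluripolar set.

By \S\ref{s_np}(b),
\[
\epsilon^{d-k}\int i\partial u_\epsilon\wedge\db u_\epsilon\wedge T^{k-1}
\wedge\omega^{d-k}\le\int u_\epsilon\bigl(T_\epsilon^d-(T'_\epsilon)^d\bigr).
\]
Therefore
\begin{multline*}
\binom dk^{-1}\!\int i\partial u_\epsilon\wedge\db u_\epsilon\wedge T^{k-1}
\wedge\omega^{d-k}+\int u_\epsilon(e^{u_\epsilon}-1)f\,dm\\
\le\int u_\epsilon(1-f)\,dm+O(\epsilon).
\end{multline*}
The right hand side tends to zero by \eqref{e_f}, and both terms on the left are
non-negative. Thus $u_\epsilon\to0$ in $L^2(m)$. Moreover, integration by parts
and Cauchy--Schwarz give
\begin{equation}\label{e_a}
\int g\,T'_\epsilon\wedge T^{k-1}\wedge\omega^{d-k}\longrightarrow\int g\,dm
\qquad\text{for every smooth }g .
\end{equation}

\medskip

\emph{Step 2: we use that $R\coloneqq FT^k$ is closed.} Since $R\le CT^k$, we
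have $T\wedge R=0$. By \S\ref{s_np}(a),
\begin{equation}\label{e_b}
\int T'_\epsilon\wedge R\wedge\omega^{d-k-1}
=\int T_\epsilon\wedge R\wedge\omega^{d-k-1}=\epsilon\int F\,dm .
\end{equation}
Smoothing truncated local potentials and applying Fatou's lemma, we see that
$T'_\epsilon\wedge R$ dominates the pointwise product
$(T'_\epsilon)_\ac\wedge R$.

\medskip

\emph{Step 3: a pointwise inequality.} On $\{F>0\}$ the measure $m$ is absolutely
continuous, and $T_\ac$ has rank $k$ at $m$-almost every point. There we set
\[
a\coloneqq\frac{(T'_\epsilon)_\ac\wedge T_\ac^{k-1}\wedge\omega^{d-k}}
{T_\ac^k\wedge\omega^{d-k}},\qquad
b\coloneqq\frac{(T'_\epsilon)_\ac\wedge T_\ac^k\wedge\omega^{d-k-1}}
{\epsilon\,T_\ac^k\wedge\omega^{d-k}} .
\]
Choose an $\omega$-orthonormal basis in which
$T_\ac=\operatorname{diag}(\tau_1,\dots,\tau_k,0,\dots,0)$, and let $\lambda_i$
be the diagonal entries of $(T'_\epsilon)_\ac$. Then
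\[
a\ge\frac1k\sum_{i\le k}\frac{\lambda_i}{\tau_i},\qquad
b=\frac1{d-k}\sum_{i>k}\frac{\lambda_i}\epsilon .
\]
The inequality of the means, Hadamard's inequality and Lemma \ref{l_BT}(4) give
\[
a^kb^{d-k}\ge\frac{\det(T'_\epsilon)_\ac}{\det(T_\epsilon)_\ac}
=e^{u_\epsilon}f .
\]
Let $g>0$ be smooth. Applying $x\ge1+\log x$ to $ga/F$ and to $b$, we obtain
\[
kga+(d-k)Fb\ge F\bigl(d+u_\epsilon+\log f+k\log(g/F)\bigr).
\]
We integrate this over $\{F>0\}$ against $m$ and let $\epsilon\to0$. By
\eqref{e_a} and \eqref{e_b},
\[
\int F\log f\,dm\le k\int\bigl(g-F-F\log(g/F)\bigr)\,dm .
\]
Fix $\delta>0$, and let $g$ tend to $F+\delta$ boundedly and $m$-almost
everywhere, with $g\ge\delta$. We get $\int F\log f\,dm\le k\delta\,m(M)$. As
$\delta$ is arbitrary, this contradicts \eqref{e_f}.
\end{proof}

\section{Recurrence}

We keep the set-up of \S\ref{s_frames}. By Lemma \ref{l_diff}, the components of
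$\Phi$ are approximately differentiable almost everywhere on $A$. This section
contains the only use of recurrence.

\begin{proposition}\label{p_rank}
Assume \eqref{e_assume} and suppose that $\F$ is recurrent.

Then the approximate differential of $\Phi$ has real rank at least $2r+4$ at
almost every point of $A$.
\end{proposition}

\begin{proof}
We work on the universal cover $\mathbb D$ of a leaf in $A_0$, with its
hyperbolic metric $\mathsf g$. We discard a null set of leaves whenever needed.
In particular, we assume that Lemmas \ref{l_estimate} and \ref{l_diff} apply and
that the leaf consists of density points of $A_0$. We transport transverse
coordinates $t$ along $\mathbb D$ by holonomy. Among the coefficients of
$q_0\,dz^2$ we choose a basis $q^1,\dots,q^r$ of $\mathcal Q$.

A \emph{lift} of a real flat normal field $v$ is a smooth real vector field $V$
along $\mathbb D$ which projects to $v$. By Lemma \ref{l_diff}, the Lie
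derivatives $\mathcal L_V\mathsf g$ and $\mathcal L_Vq^a$ are well defined
tensors on $\mathbb D$. We call $V$ \emph{special} if
\[
\mathcal L_V\mathsf g=0\qquad\text{and}\qquad\mathcal L_Vq^a\in\mathcal Q
\quad\text{for all }a .
\]
The special lifts, for varying $v$, form a real vector space $\mathcal S$.

\medskip

\emph{Step 1: $\mathcal S$ is isomorphic to $\ker d\Phi_y$, for every $y\in A$
over the leaf.} The variation of $\mathsf g$ along any lift preserves the
curvature. Since $\mathbb D$ is simply connected, this variation is the Lie
derivative along a field tangent to $\mathbb D$. So every $v$ has a lift with
$\mathcal L_V\mathsf g=0$, unique up to a Killing field. Killing fields act
simply transitively on the unit tangent bundle. Hence every vector $w$ at $y$
with $d\varrho(w)=0$ is induced by a unique such $V$.

The operator $\mathcal L_V$ then commutes with covariant differentiation, and the
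$\mathcal L_Vq^a$ are holomorphic. The $g_J$ are the affine Pl\"ucker coordinates
of the span of the covariant jets of $q^1,\dots,q^r$ at $y$. So $dg_J(w)=0$ for
all $J$ if and only if each $\mathcal L_Vq^a$ has the same infinite jet as an
element of $\mathcal Q$. By analytic continuation, this means that $V$ is
special. In particular, $\mathcal S$ is intrinsic and varies measurably.

\medskip

\emph{Step 2: each $v$ has at most one special lift.} Let
$\mathfrak h\subset\mathcal S$ be the algebra of Killing fields which preserve
$\mathcal Q$. It is a proper subalgebra of the Killing algebra. Indeed, in a disc
coordinate the complexified Killing algebra contains $z^2\partial_z$, which sends
$z^l\,dz^2$ to $(l+4)z^{l+1}dz^2$ and so preserves no non-zero finite dimensional
space.

A unit tangent vector identifies $\mathfrak h$ with a subspace of
$\mathfrak{sl}_2(\mathbb R)$. Along the geodesic flow this subspace moves by the
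adjoint action of the diagonal subgroup. The only recurrent points of this action
on a Grassmannian are its fixed points. By recurrence, $\mathfrak h$ is
normalised by the translations along almost every geodesic of $\mathbb D$. Thus
$\mathfrak h$ is an ideal, and so it is zero.

\medskip

\emph{Step 3: if $v\in\mathcal K$, then the lift $V_v$ defined by
$\theta(V_v)=0$ is special.} Let $w$ be the vector at $y$ over $v$ which is
killed by $\theta$ and $\vartheta$. It is killed by all the $Q_j$. By
\eqref{e_kernel}, it also lies in the kernel of $c$ and of all derivatives of $c$
along the leaf. So \eqref{e_bianchi} gives $\iota_wdQ_j=0$. Contracting
\[
dQ_J=dg_J\wedge Q_{J_0}+g_J\,dQ_{J_0}
\]
with $w$ shows that $w\in\ker d\Phi_y$. By Step 1, $v$ has a special lift which
is killed by $\theta$ at $p(y)$. By Step 2 this lift does not depend on $y$, so
it equals $V_v$.

\medskip

\emph{Step 4: if $v$ has a special lift $V$, then $v\in\mathcal K$.} By the first
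equation in \eqref{e_theta}, $V_v$ preserves the hyperbolic area form. So $V-V_v$
is a divergence free field on $\mathbb D$, and its $\partial_z$-component is
$ie^{-\varphi}H_{\bar z}$ for a real function $H$. The $\partial_z$-component of
$V$ is holomorphic. Hence the second equation in \eqref{e_theta} gives
\[
H_{zz}-\varphi_zH_z=i\,q_0(v).
\]
Applying $\partial_{\bar z}$ shows that $e^{-\varphi}H_{z\bar z}-H$ is constant.
We normalise $H$ so that this constant is zero. Then
\begin{equation}\label{e_hess}
\nabla^2H=H\mathsf g+2\operatorname{Re}(iq_v).
\end{equation}

The function $H$ depends linearly on $V\in\mathcal S$. By Steps 2 and 3, it
vanishes when $v\in\mathcal K=\ker c$. So there is a finite measurable function
$b$ on $A_0$, independent of $V$, such that
\[
|H|+|dH|\le b\,c(v)^{1/2}.
\]
Fix $x\in\mathbb D$. Let $\ell_\tau$ be the unit speed geodesic leaving $x$ at
angle $\tau$, and let $h\coloneqq H\circ\ell_\tau$. By \eqref{e_hess},
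\begin{equation}\label{e_ode}
\frac d{ds}\Bigl(e^{-s}(h+h')\Bigr)
=2e^{-s}\operatorname{Re}\bigl(iq_v(\ell'_\tau,\ell'_\tau)\bigr).
\end{equation}
By Lemma \ref{l_estimate}(2) and Borel--Cantelli, for almost every $\tau$ we have
$c(v)(\ell_\tau(s))\le e^{3s/2}$ for all large integers $s$. By recurrence, for
almost every $(x,\tau)$ the function $b\circ\ell_\tau$ is bounded along an
infinite sequence of integers. Along this sequence $e^{-s}(h+h')\to0$.

By Lemma \ref{l_estimate}, the right hand side of \eqref{e_ode} has norm
$O(e^{-s/2})$ in $L^2(d\tau)$. We may therefore integrate, and for almost every
$x$ we get
\[
H(x)+dH_x(\ell'_\tau(0))=-2\int_0^\infty e^{-s}\operatorname{Re}
\bigl(iq_v(\ell'_\tau,\ell'_\tau)\bigr)\,ds
\]
in $L^2(d\tau)$. The left hand side has only the Fourier modes $0$ and $\pm1$. In
a disc coordinate centred at $x$, the term $z^l\,dz^2$ of $q_v$ contributes only
the modes $\pm(l+2)$ to the right hand side. Hence both sides vanish. Thus $H=0$,
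and $q_v=0$ by \eqref{e_hess}.

\medskip

By Steps 1, 2 and 4, the kernel of $d\Phi$ has real dimension at most
$\dim_{\mathbb R}\mathcal K=2(n-1-r)$. As $\dim_{\mathbb R}\widehat Y=2n+2$, the
Proposition follows.
\end{proof}

\section{Abundance}

\subsection{Producing algebraic subvarieties}

\begin{proof}[Proof of Theorem \ref{t_main}(2)]
Let $r\coloneqq\Var\F$, so that $\nu(L)=r+1$. If $r+1=n$ then $K_\F$ is big and
there is nothing to prove. So we assume that $e\coloneqq n-r-1\ge1$. By
\eqref{e_nef}, the assumption \eqref{e_assume} holds.

We apply Proposition \ref{p_measurable} to $\widehat T$ on $\widehat Y$, with
$k=r+2$. By part (2), all the functions $F$ of Proposition \ref{p_closed} are
$\Sigma$-measurable. Varying $\chi$ and the $a_J$ and taking ratios, we see that
$A\in\Sigma$ and that $\Phi$ is $\Sigma$-measurable. Let
\[
R\coloneqq\mathbf 1_A\np{\widehat T^{r+2}},
\]
which is a non-zero, absolutely continuous, positive current of bidimension
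$(e,e)$. By part (1), $h(\Phi)R$ is closed for every bounded Borel function $h$.

We disintegrate $R=\int R_\lambda\,d\mu(\lambda)$ along $\Phi$, where $R_\lambda$
is a positive current carried by $\Phi^{-1}(\lambda)$. For every test form $\eta$
and every $h$ we have
\[
\int h(\lambda)\langle R_\lambda,d\eta\rangle\,d\mu(\lambda)=0 .
\]
Letting $\eta$ run through a countable dense set, we deduce that $R_\lambda$ is
closed for $\mu$-almost every $\lambda$.

By Proposition \ref{p_rank} and Whitney's theorem \cite[3.1.16]{Fed69}, almost
all of $A$ is covered by countably many Borel sets, on each of which $2r+4$ real
components of $\Phi$ agree with a $C^1$ submersion. So, for $\mu$-almost every
$\lambda$, the current $R_\lambda$ is carried by countably many $C^1$
submanifolds of real dimension $2e$. A finite measure gives no mass to a set of
finite $2e$-dimensional Hausdorff measure on which its $2e$-density is zero
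\cite[2.10.19]{Fed69}. Thus $R_\lambda$ is carried by the set where its Lelong
number is positive. By Siu's theorem \cite{Siu74}, $R_\lambda$ is a countable
positive combination of subvarieties of dimension $e$.

At almost every one of its points, each of these subvarieties is tangent to
$\ker\widehat T_\ac$. This kernel projects isomorphically onto $\ker T_\ac$. So
their images in $Y$ again have dimension $e$. By \eqref{e_That}, $p_*R$ is a
constant multiple of $\mathbf 1_{A_0}T_\ac^{r+1}\le\np{T^{r+1}}$. Let $\omega$ be
a K\"ahler class on $Y$. Since $L$ is nef, \eqref{e_nef} gives
\[
0\le\{p_*R\}\cdot L\cdot\omega^{e-1}\le C\,L^{r+2}\cdot\omega^{e-1}=0 .
\]
Hence $L$ is numerically trivial on every component of $p_*R_\lambda$, for
$\mu$-almost every $\lambda$.

As $R$ is absolutely continuous, we have shown the following. Outside any given
null set, there is a point $y\in Y$ which is a smooth point of a subvariety $W$
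with
\[
\dim W=e,\qquad L|_W\equiv0,\qquad T_yW=\ker T_\ac(y).
\]
The form $T_\ac$ is positive along the leaves, so $\G$ is not tangent to $W$ at
$y$.

\medskip

Let $f\colon X\dashrightarrow Z$ be the nef reduction of $K_\F$ \cite{BCE02}. It
is almost holomorphic, $K_\F$ is numerically trivial on its general fibres, and
$\dim Z\ge\nu(K_\F)$. It contracts every $K_\F$-trivial curve through a very
general point. Taking $y$ very general, we see that $f$ contracts $\pi(W)$. Thus
$\dim Z=r+1=\nu(K_\F)$, and $W$ is a fibre of $f\circ\pi$. In particular, $\G$ is
not tangent to the general fibre.

Now let $W$ be a general fibre of $f\circ\pi$. The differential of $f\circ\pi$
gives a non-zero map
\[
T_\G|_W\longrightarrow\mathcal O_W^{\oplus(r+1)},
\]
so $(L+E)|_W$ is effective. The variety $\pi(W)$ is normal and $E|_W$ is
exceptional over it. Hence a multiple of $K_\F|_{\pi(W)}$ is effective and
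numerically trivial, and therefore trivial. It also follows that the components
of the map above are proportional. This says that $\F$ projects to a rank one
foliation on $Z$.

Finally, $K_\F$ is nef and $\mathbb Q$-linearly trivial on the general fibre of
$f$. After flattening $f$, Zariski's lemma shows that the pull-back of $K_\F$ is
$\mathbb Q$-linearly equivalent to the pull-back of a $\mathbb Q$-divisor $D_Z$
on a smooth model of $Z$ (cf. the proof of \cite[Proposition 2.1]{Kaw85}). Then
$D_Z$ is nef with $\nu(D_Z)=\dim Z$. So $D_Z$ is big, and
$\kappa(K_\F)=\nu(K_\F)$.
\end{proof}

\subsection{Numerical dimension two}

\begin{proof}[Proof of Theorem \ref{t_two}]
If $\F$ is not Fuchsian then $\Var\F\ge1$. By Theorem \ref{t_main}(1) we have
$\Var\F=1$, and Theorem \ref{t_main}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_smooth}]
A smooth foliation has canonical singularities \cite[Lemma 5.9]{Dru21}. By
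\cite{Can93}, the weights $\varphi$ are continuous. So $K_\F$ is nef, $T^k$
represents $(2\pi K_\F)^k$, and $\gamma$ is a Bedford--Taylor form on all of $X$.
As $T\ne0$, we have $\nu(K_\F)\ge1$. By Lemma \ref{l_recurrent} and Theorem
\ref{t_two}, it is enough to show that a Fuchsian $\F$ with $T^3=0$ has
$K_\F^2\equiv0$.

Since $q_0=0$, we have $\theta_{\bar z}=0$ and
$\sigma_{\bar z}=e^\varphi\theta\wedge\db\varphi$. Hence
\[
\db\theta=-\db\varphi\wedge\theta-e^{-\varphi}(\sigma+\gamma)_{\bar z}
=-e^{-\varphi}\gamma_{\bar z}.
\]
The form $\sigma+\gamma$ is closed and $\sigma=\theta\wedge\db\varphi_z$, so
$\db\gamma=\gamma_{\bar z}\wedge\bar\theta$. Conjugating gives
$\partial\gamma=\gamma_z\wedge\theta$ and
$\partial\bar\theta=e^{-\varphi}\gamma_z$. By \eqref{e_elliptic} we have
$\gamma_{z\bar z}=e^\varphi\gamma$, and therefore
\[
\partial\db\gamma=\sigma\wedge\gamma+e^{-\varphi}\gamma_z\wedge\gamma_{\bar z}.
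\]
Contracting $T^3=0$ with $\partial_z$ and $\partial_{\bar z}$ gives $\gamma^2=0$.
Applying $\partial_z\partial_{\bar z}$ to this yields
$\gamma_z\wedge\gamma_{\bar z}=0$. Thus
$T^2=-2\sigma\wedge\gamma=-2\partial\db\gamma$ is exact, as required.
\end{proof}

\section{Examples}\label{s_examples}

We finish with two examples concerning the hypotheses. Let
$M=\Gamma\backslash(\mathbb H\times\mathbb H)$ be a smooth compact irreducible
quotient of the bidisc, with coordinates $(z_1,z_2)$. Let $\F_1$ be the foliation
generated by $\partial_{z_1}$ and let $K_1$ be its canonical divisor. Then $K_1$
is nef, $\nu(K_1)=1$, and no positive multiple of $K_1$ has a non-zero section
\cite{McQ08}.

\subsection{Positive variation is needed}

The foliation $\F_1$ is smooth and hyperbolic. It is recurrent because $K_M-K_1$
is nef, and it is Fuchsian because $S=0$ in the coordinate $z_1$. Thus
$\nu(K_1)=1+\Var\F_1$, but abundance fails. Taking the product with a curve shows
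that the case $\nu=1$ in Theorem \ref{t_smooth} is a genuine exception on
threefolds.

\subsection{A pair with wandering leaves}

Let $P\coloneqq\Gamma\backslash(\mathbb H\times\mathbb H\times\mathbb P^1)$,
where $\Gamma$ acts on the coordinate $w$ of $\mathbb P^1$ through its first
factor. Let $\F$ be generated by $\partial_{z_1}$ and let
$\Delta\coloneqq\{w=z_1\}$. Then $K_\F$ is the pull-back of $K_1$. The divisor
$\Delta\simeq M$ is transverse to $\F$, with normal bundle $-K_1$.

It follows that $N\coloneqq K_\F+\frac12\Delta$ is nef, with
$N^2=\frac34K_\F\cdot\Delta\not\equiv0$ and $N^3=0$. The direct image on $M$ of
$\mathcal O_P(2lN)$ is filtered by the line bundles $jK_1$ with $l\le j\le2l$.
Hence $\nu(N)=2$ and $\kappa(N)=-\infty$.

The Schwarzian of the orbifold Poincar\'e metric vanishes where
$\operatorname{Im}w<0$ and has a pole along $\Delta$, so it is not meromorphic.
Every leaf with $\operatorname{Im}w>0$ meets $\Delta$ exactly once, so recurrence
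fails. Thus the analogue of Theorem \ref{t_two} for pairs is false without
recurrence.

\end{document}
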